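\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\cem}{\circledast}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bn}{\mathbf{n}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Almost idempotent maps and injectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A unital completely positive map $\Phi$ is called $\eta$-idempotent if $\|\Phi^2-\Phi\|_\cb\le\eta$. A Banach space is called $\lambda$-injective if it is the range of a projection of norm at most $\lambda$ on every Banach space containing it. We prove that, for $\eta$ below an absolute constant, every $\eta$-idempotent map on an injective C$^*$-algebra is within $O(\eta)$ of an approximate retraction onto an injective C$^*$-algebra. This extends a theorem of Kitaev from matrix algebras to infinite dimensions. We also solve the $P_\lambda$ problem for $\lambda$ close to one: every $(1+\epsilon)$-injective Banach space is $(1+O(\epsilon))$-isomorphic to a $1$-injective space. Likewise, the range of a projection of norm $1+\epsilon$ on an $L_1$-space is $(1+O(\epsilon))$-isomorphic to an $L_1$-space.
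\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a unital C$^*$-algebra and let $L:N\to N$ be a unital completely positive (UCP) map with $L^2=L$. Choi and Effros~\cite{CE} proved that the range of $L$ is a C$^*$-algebra under the product $a\cem b=L(ab)$. The algebras obtained in this way from $N=B(H)$ are the injective C$^*$-algebras. There is an older commutative counterpart. A Banach space is $\lambda$-injective, or a $P_\lambda$ space, if it is the range of a projection of norm at most $\lambda$ on every Banach space containing it. By theorems of Goodner, Nachbin, Kelley and Hasumi, the $1$-injective spaces are the spaces $C(K)$ with $K$ extremally disconnected. Dually, the range of a contractive projection on an $L_1$-space is isometric to an $L_1$-space. See Lacey~\cite{La} for these results.

All these theorems have exact hypotheses, and we ask what survives when the hypotheses hold approximately. The classical $P_\lambda$ problem asks whether every $\lambda$-injective space is isomorphic to a $1$-injective one; see the survey~\cite{Z3}. For $\lambda$ close to one there are several partial results. Lindenstrauss~\cite{Li} showed that a space which is $\lambda$-injective for every $\lambda>1$ is $1$-injective. Amir~\cite{Am} and Isbell and Semadeni~\cite{IS} showed that a $C(K)$ space which is $\lambda$-injective for some $\lambda<2$ is $1$-injective. Zippin~\cite{Z1,Z2} settled the finite-dimensional case: a $(1+\epsilon)$-injective space of dimension $n$ is close to $\ell_\infty^n$, uniformly in $n$, and there is a similar result for projections on $\ell_1^n$. We know of no earlier result that covers arbitrary infinite-dimensional spaces.

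The noncommutative question was taken up by Kitaev~\cite{Ki}. He showed that a UCP map with $\|\Phi^2-\Phi\|_\cb\le\eta$ determines an approximately associative algebra. When $\Phi$ acts on a matrix algebra $N$, he went on to construct a C$^*$-algebra $B$ and UCP maps $\Delta:B\to N$ and $\Upsilon:N\to B$ such that
\begin{equation}\label{goal}
\|\Delta\Upsilon-\Phi\|_\cb\le C\eta,\qquad \|\Upsilon\Delta-\id_B\|_\cb\le C\eta,
\end{equation}
where $C$ is an absolute constant. His construction assembles $B$ from minimal approximate projections, and it depends on finite dimensionality.

In this paper we establish \eqref{goal} for every injective C$^*$-algebra $N$, in particular for $B(H)$ with $H$ arbitrary (see Theorem~\ref{main}). The algebra $B$ is injective. If $N$ is a von Neumann algebra and $\Phi$ is normal, then $B$ can be taken to be a von Neumann algebra and the two maps to be normal (see Theorem~\ref{normal}). We deduce that, for $\epsilon$ below an absolute constant, every real or complex $(1+\epsilon)$-injective Banach space is within Banach--Mazur distance $1+C\epsilon$ of a $1$-injective space. We also deduce that a $(1+\epsilon)$-complemented subspace of an $L_1$-space is within the same distance of an $L_1$-space (see Theorem~\ref{banach}). The linear order of these estimates cannot be improved. The admissible sizes of $\eta$ and $\epsilon$ come from a compactness argument and are not explicit, and we obtain nothing for large $\lambda$.

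The method has a parallel in the boundary expectations of Jankowski, Markiewicz and Powers~\cite[Section~3]{JMP}. In their study of E$_0$-semigroups they pass from a family of completely positive maps to a cluster point which is exactly idempotent. They apply this to a $2\times2$ block map, and use the Choi--Effros algebra of the limit to control the off-diagonal corner by the diagonal entries. A similar pattern appears twice here. First we place the defect of associativity in the corner of a block map, and show in the limit algebra that it is a coboundary. Later we place a Banach space projection in the corner of an almost idempotent map, and identify its range by a fibrewise argument resembling \cite[Lemma~3.3]{JMP}.

Several ingredients are borrowed. The correction of a product by cohomological iteration goes back to Johnson~\cite{Jo} and Raeburn and Taylor~\cite{RT}. It was used for nearby operator algebras by Ricard and Roydor~\cite{RR}. Kitaev discusses it in the present setting, where the obstacle is the lack of an averaging procedure with dimension-free bounds. Theorem~\ref{cocycle} replaces averaging by one application of injectivity. Its exact prototype is the vanishing theorem of Christensen, Effros and Sinclair~\cite{CES}, and its proof adapts the $2\times2$ matrix proof of Wittstock's module extension theorem (see \cite{Pa}).

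Section~\ref{sec-prelim} collects terminology and elementary estimates. In Section~\ref{sec-limit} we introduce limit expectations and solve the approximate cocycle equation. Section~\ref{sec-fact} contains the factorization theorem, and Sections~\ref{sec-normal} and~\ref{sec-comm} treat normal maps and Banach spaces.

\section{Preliminaries}\label{sec-prelim}

All C$^*$-algebras are unital. We write $O(\delta)$ for a term whose norm is at most an absolute constant times $\delta$. For maps between operator spaces this refers to the completely bounded norm. A parameter is \emph{small} if it is below a suitable absolute constant.

\subsection{Completely bounded maps}
A multilinear map of operator spaces is amplified by the rule of matrix multiplication, for instance $f_n(a,b)_{ij}=\sum_l f(a_{il},b_{lj})$. Then $\|f\|_\cb=\sup_n\|f_n\|$ is the completely bounded norm of the linearization of $f$ on the Haagerup tensor product $\otimes_h$. We usually omit the subscript on amplifications.

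An operator space $X$ is \emph{$\lambda$-injective} if every complete contraction into $X$ extends to any larger operator space with completely bounded norm at most $\lambda$. Injective means $1$-injective. The algebra $B(H)$ is injective, and a C$^*$-algebra $N\subseteq B(H)$ is injective if and only if it is the range of a UCP idempotent on $B(H)$. We will use the following facts. For the first three see \cite{Pa}; the last is due to Christensen~\cite{Ch}.
\begin{enumerate}
\item[(F1)] A $*$-preserving completely bounded map $\phi$ from a C$^*$-algebra to an injective C$^*$-algebra has the form $\phi_+-\phi_-$, with $\phi_\pm$ completely positive and $\|\phi_++\phi_-\|\le\|\phi\|_\cb$.
\item[(F2)] Let $N$ be a C$^*$-algebra and $E$ an operator space. Every complete contraction $N\otimes_hE\to B(H)$ has the form $x\otimes e\mapsto V^*\pi(x)w(e)$. Here $\pi$ is a unital representation of $N$ on a Hilbert space $K$, which may be taken faithful, $V:H\to K$ is a contraction, and $w:E\to B(H,K)$ is a complete contraction.
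\item[(F3)] If $\phi$ is UCP, then $\phi(y)^*\phi(y)\le\phi(y^*y)$ and
\[
\|\phi(xy)-\phi(x)\phi(y)\|\le\|x\|\,\|\phi(y^*y)-\phi(y)^*\phi(y)\|^{1/2}.
\]
\item[(F4)] A completely bounded derivation $D$ from a C$^*$-subalgebra of $B(K)$ into $B(K)$ is implemented by an operator of norm at most $\|D\|_\cb$.
\end{enumerate}

\begin{lemma}\label{nearucp}
Let $\phi:B\to N$ be a $*$-preserving map of C$^*$-algebras, with $N$ injective. Suppose that $\|\phi\|_\cb\le1+\delta$ and $\|\phi(1)-1\|\le\delta$, with $\delta$ small. Then there is a UCP map equal to $\phi+O(\delta)$.
\end{lemma}
\begin{proof}
In the notation of (F1), $2\phi_-(1)=(\phi_++\phi_-)(1)-\phi(1)\le2\delta$. Hence $\phi_-=O(\delta)$ and $c=\phi_+(1)=1+O(\delta)$. Take $c^{-1/2}\phi_+(\cdot)c^{-1/2}$.
\end{proof}

\begin{lemma}\label{module}
Let $\Delta:B\to N$ and $\Upsilon:N\to B$ be UCP maps of C$^*$-algebras with $\|\Upsilon\Delta-\id\|_\cb\le\delta$, where $\delta$ is small. Then for all contractions $x\in M_n(N)$ and $b\in M_n(B)$,
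\[
\Upsilon(x\Delta(b))=\Upsilon(x)b+O(\sqrt\delta),\qquad \Upsilon(\Delta(b)x)=b\Upsilon(x)+O(\sqrt\delta).
\]
Furthermore, a C$^*$-subalgebra of $B$ is commutative if its image under $\Delta$ consists of commuting elements.
\end{lemma}
\begin{proof}
For $y=\Delta(b)$ we have
\[
0\le\Upsilon(y^*y)-\Upsilon(y)^*\Upsilon(y)\le\Upsilon\Delta(b^*b)-\Upsilon(y)^*\Upsilon(y)=O(\delta).
\]
The first formula follows from (F3), and the second by taking adjoints. In particular $ab=\Upsilon(\Delta(a)\Delta(b))+O(\sqrt\delta)$ for contractions $a,b\in B$. Thus commutators of contractions in the given subalgebra are $O(\sqrt\delta)$. But a noncommutative C$^*$-algebra contains an element $a$ of norm one with $a^2=0$, and then $\|a^*a-aa^*\|=1$.
\end{proof}

\subsection{Choi--Effros algebras}
Let $L$ be a UCP idempotent on a C$^*$-algebra $\cN$, with range $\cA$. By \cite{CE}, $(\cA,\cem)$ is a C$^*$-algebra whose involution, matrix norms and matrix order are inherited from $\cN$. Moreover $L(ax)=a\cem L(x)$ and $L(xa)=L(x)\cem a$ for $a\in\cA$ and $x\in\cN$. Applying this to words in $\cA$ gives
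\begin{equation}\label{ce}
L(dx)=L(d)\cem L(x),\qquad L(xd)=L(x)\cem L(d)\qquad(d\in C^*(\cA),\ x\in\cN),
\end{equation}
where $C^*(\cA)$ is the C$^*$-subalgebra of $\cN$ generated by $\cA$. The Schwarz inequality gives
\begin{equation}\label{schwarz}
a^*a\le a^*\cem a\qquad(a\in\cA).
\end{equation}

\subsection{Almost idempotent maps}

\begin{definition}
A UCP map $\Phi:N\to N$ is \emph{$\eta$-idempotent} if $\|\Phi^2-\Phi\|_\cb\le\eta$. A \emph{symmetry} of a C$^*$-algebra is a multiplicative $*$-preserving bijection which is linear or conjugate-linear. A \emph{symmetry group} of $\Phi$ is a finite group of symmetries of $N$ commuting with $\Phi$.
\end{definition}

Let $\eta$ be small. Following \cite{Ki}, we define, by the binomial series,
\[
P=\tfrac12\Big(\id+(2\Phi-\id)\big(\id+4(\Phi^2-\Phi)\big)^{-1/2}\Big).
\]
Since $(2\Phi-\id)^2=\id+4(\Phi^2-\Phi)$, the map $P$ is idempotent, and $P=\Phi+O(\eta)$. It is a limit of real polynomials in $\Phi$ without constant term. It is unital and $*$-preserving, and it commutes with every symmetry group of $\Phi$. We set
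\[
A=P(N),\qquad m_0(a,b)=P(ab)\quad(a,b\in A).
\]
For a bilinear map $m:A\times A\to A$, the \emph{associator} is $\alpha(m)(a,b,c)=m(m(a,b),c)-m(a,m(b,c))$. The next estimate is Kitaev's~\cite{Ki}; we include a proof.

\begin{lemma}\label{assoc}
We have $\alpha(m_0)=O(\eta)$.
\end{lemma}
\begin{proof}
The amplifications of $\Phi$ are $\eta$-idempotent, so it suffices to consider contractions $a,b,c\in A$. They are fixed by $\Phi$ up to $O(\eta)$. Write $\Phi=V^*\pi(\cdot)V$ in Stinespring form, and put $D(x)=(1-VV^*)\pi(x)V$ and $d(x)=D(x)^*D(x)$. Then
\[
\pi(x)V=V\Phi(x)+D(x),\qquad D(x)^*D(y)=\Phi(x^*y)-\Phi(x)^*\Phi(y).
\]
The second identity shows that $\Phi(d(x))=O(\eta)$ for every contraction $x\in A$. The first shows that, for $0\le y\le1$,
\[
\Phi(c^*yc)\le2\|\Phi(y)\|+2d(c).
\]
Taking $y=d(b)$ and applying $\Phi$ once more, we obtain $\Phi(c^*d(b)c)=O(\eta)$. Next, $D(bc)=D(b)\Phi(c)+(1-VV^*)\pi(b)D(c)$, so that
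\[
d(bc)\le2\Phi(c)^*d(b)\Phi(c)+2d(c).
\]
Hence $\Phi(d(bc))=O(\eta)$. By the Cauchy--Schwarz inequality for the positive form $\Phi(D(x)^*D(y))$,
\[
\Phi^2(abc)-\Phi(\Phi(a)\Phi(bc))=\Phi\big(D(a^*)^*D(bc)\big)=O(\eta).
\]
Thus $P(aP(bc))=P(abc)+O(\eta)$. Taking adjoints gives the same formula for $P(P(ab)c)$.
\end{proof}

\section{Limit expectations}\label{sec-limit}

Let $\Phi_k$ be an $\eta_k$-idempotent map on $N_k$, where $\eta_k\to0$, and fix a free ultrafilter $\cU$ on $\mathbb N$. Given a sequence $\bn=(n_k)$ of positive integers and operator spaces $F_k$, the \emph{limit space} of the $F_k$ is the ultraproduct $\prod_\cU M_{n_k}(F_k)$. We write $\cN$ and $\cA$ for the limit spaces of the $N_k$ and the $A_k$.

\begin{definition}
The \emph{limit expectation} associated with $\bn$ is the map $L:\cN\to\cN$ induced by the amplifications of the $\Phi_k$.
\end{definition}

The map $L$ is a UCP idempotent. It is also induced by the $P_k$. Hence its range is $\cA$, and the products $m_0$ induce its Choi--Effros product $\cem$.

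More generally, linear or multilinear maps $f_k$ with $\sup_k\|f_k\|_\cb<\infty$ induce a map of limit spaces, which we denote by $f$. By choosing matrices at which the norms are nearly attained, we see that
\begin{equation}\label{transfer}
\lim_\cU\|f_k\|_\cb=0\quad\Longleftrightarrow\quad f=0\text{ for every }\bn.
\end{equation}

For a single almost idempotent map, let $C^n$ be the Banach space of completely bounded $n$-linear maps $A^n\to A$. Norms of elements of $C^n$ are always completely bounded norms. Given $m\in C^2$, define $\partial_m:C^n\to C^{n+1}$ by
\begin{align*}
(\partial_mf)(a_0,\dots,a_n)={}&m(a_0,f(a_1,\dots,a_n))+\sum_{i=1}^n(-1)^if(a_0,\dots,m(a_{i-1},a_i),\dots,a_n)\\
&+(-1)^{n+1}m(f(a_0,\dots,a_{n-1}),a_n).
\end{align*}
We abbreviate $\partial_{m_0}$ to $\partial$.

\begin{theorem}\label{cocycle}
There is an absolute constant $\eta_1>0$ with the following property. Let $\Phi$ be an $\eta_1$-idempotent map on an injective C$^*$-algebra, and let $g\in C^3$ satisfy $\|\partial g\|\le\eta_1\|g\|$. Then there is $h\in C^2$ such that
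\[
\|h\|\le2\|g\|,\qquad\|\partial h-g\|\le\tfrac14\|g\|.
\]
\end{theorem}
\begin{proof}
We may assume that $N=B(H)$. Indeed, composing $\Phi$ on the right with a UCP idempotent from $B(H)$ onto $N$ changes neither $A$ nor $m_0$. Suppose that the theorem fails. Then there are $\eta_k$-idempotent maps on $N_k=B(H_k)$, and cochains $g_k$ of norm one, such that $\eta_k\to0$, $\|\partial g_k\|\to0$, and no $h$ as in the statement exists for any $k$. We will construct $h_k$ with $\lim_\cU\|h_k\|\le1$ and $\lim_\cU\|\partial h_k-g_k\|=0$, which is a contradiction. The index $k$ is suppressed where possible. Identities asserted \emph{in the limit} hold for every $\bn$.

\smallskip
\emph{Step 1: a lifting of $g$.} By (F2), there are a faithful representation $\pi:N\to B(K)$, a contraction $V:H\to K$ and a complete contraction $w:A\otimes_hA\to B(H,K)$ such that
\[
\|P\|_\cb^{-1}\,g(Px,b,c)=V^*\pi(x)w(b,c)\qquad(x\in N,\ b,c\in A).
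\]
Let $E=A\otimes_hA\otimes_hA$, and define $u:E\to B(H,K)$ by
\[
u(a,b,c)=\pi(a)w(b,c)-w(m_0(a,b),c)+w(a,m_0(b,c))-w(a,b)c.
\]
These maps are completely bounded, uniformly in $k$. In the limit, for $x\in\cN$ and $a,b,c\in\cA$, equation \eqref{ce} gives
\begin{align*}
L\big(V^*\pi(x)u(a,b,c)\big)={}&g(Lx\cem a,b,c)-g(Lx,a\cem b,c)\\
&+g(Lx,a,b\cem c)-g(Lx,a,b)\cem c.
\end{align*}
Since $\partial g=0$ in the limit, the right side equals $Lx\cem g(a,b,c)$. By \eqref{transfer}, the difference of the two sides comes from $4$-linear maps tending to zero in completely bounded norm. Therefore
\begin{equation}\label{lift}
L\big(V^*\pi(x)u(e)\big)=L(x)\cem g(e)
\end{equation}
for every $x\in\cN$ and every $e$ in the limit space of the spaces $E$.

\smallskip
\emph{Step 2: a norm inequality for block matrices.} Let $F=A\oplus_\infty A\oplus_\infty E$. Define $\bu:F\to B(H\oplus K)$ and $\bv:F\to M_2(N)$ by
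\[
\bu(a,b,e)=\begin{pmat}a&0\\u(e)&\pi(b)\end{pmat},\qquad
\bv(a,b,e)=\begin{pmat}a&0\\g(e)&b\end{pmat}.
\]
We claim that $\|\bv(f)\|\le\|\bu(f)\|$ in the limit.

Recall that if $\|a\|,\|b\|<1$, $r=(1-bb^*)^{1/2}$ and $s=(1-a^*a)^{1/2}$, then
\begin{equation}\label{tri}
\left\|\begin{pmat}a&0\\z&b\end{pmat}\right\|\le1\quad\Longleftrightarrow\quad\|r^{-1}zs^{-1}\|\le1.
\end{equation}
Indeed, both conditions say that the row $(zs^{-1},\,b)$ is a contraction.

Suppose that $f=(a,b,e)$ satisfies $\|\bu(f)\|<1$ in the limit. Then $\|a\|<1$, and $\|b\|<1$ because $\pi$ is faithful. The corresponding $r$ and $s$ are invertible elements of $C^*(\cA)$. By \eqref{tri}, $y=\pi(r^{-1})u(e)s^{-1}$ is a contraction. Hence so is $q=L(V^*y)$. By \eqref{ce} and \eqref{lift},
\[
q=L(r^{-1})\cem g(e)\cem L(s^{-1}),\qquad\text{and so}\qquad L(rqs)=g(e).
\]
By \eqref{tri} again, $\left(\begin{smallmatrix}a&0\\rqs&b\end{smallmatrix}\right)$ is a contraction in $M_2(\cN)$. Its image under $L$ is $\bv(f)$, and the claim follows.

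\smallskip
\emph{Step 3: extension.} The claim holds for every $\bn$. So there are numbers $t_k>0$ with $\lim_\cU t_k=0$ such that, for all $n$ and all $f\in M_n(F_k)$,
\[
\|\bv(f)\|\le\|\bu(f)\|+t_k^2\|f\|\le(1+t_k)\max\big(\|\bu(f)\|,\,t_k\|f\|\big).
\]
Thus $(\bu(f),t_kf)\mapsto\bv(f)$ is a map of completely bounded norm at most $1+t_k$, defined on a subspace of $B(H\oplus K)\oplus_\infty F$. Extend it to the whole space with the same norm, using the injectivity of $M_2(N)$, and let $\Psi$ be the restriction of the extension to the first summand. Then
\[
\|\Psi\|_\cb\le1+t_k,\qquad\|\Psi\bu-\bv\|_\cb\le t_k(1+t_k).
\]
In the limit, $\Psi$ is a complete contraction and $\Psi\bu=\bv$. It is unital, since $\bu(1,1,0)=1$, and hence it is UCP.

\smallskip
\emph{Step 4: the corner is a bimodule map.} In the limit, $\Xi=L\Psi$ is a UCP map into the C$^*$-algebra $M_2(\cA,\cem)$. Let $a,b\in\cA$ and $j=\bu(a,b,0)$. By (F3) and \eqref{schwarz},
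\[
\Xi(j)^*\cem\Xi(j)\le\Xi(j^*j)\le\Xi\big(\bu(a^*\cem a,\,b^*\cem b,\,0)\big)=\Xi(j)^*\cem\Xi(j).
\]
The same holds for $j^*$. By (F3), it follows that $\Xi(zj)=\Xi(z)\cem\Xi(j)$ and $\Xi(jz)=\Xi(j)\cem\Xi(z)$ for all $z$.

For each $k$, define $T:B(H,K)\to A$ by
\[
T(y)=P\left(\left[\Psi\begin{pmat}0&0\\y&0\end{pmat}\right]_{21}\right).
\]
In the limit, $T$ is the lower left corner of $\Xi$, and so
\[
T(\pi(b)y)=b\cem T(y),\qquad T(ya)=T(y)\cem a,\qquad T(u(e))=g(e).
\]
Put $h=T\circ w\in C^2$. Then $\lim_\cU\|h_k\|\le1$. By the definition of $u$, the three identities above give $\partial h=T\circ u=g$ in the limit. An appeal to \eqref{transfer} finishes the proof.
\end{proof}

\section{Factorization}\label{sec-fact}

We first correct the product $m_0$. In the next proposition, $\Phi$ is an $\eta$-idempotent map on an injective C$^*$-algebra $N$, $\eta$ is small, and $G$ is a symmetry group of $\Phi$.

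\begin{prop}\label{product}
There is a $G$-equivariant associative product $m=m_0+O(\eta)$ on $A$ such that $B=(A,m)$, with the involution of $N$ and a suitable norm, is a C$^*$-algebra. Its unit is $1+O(\eta)$. The identity map $\iota:B\to A$ and its inverse have completely bounded norms $1+O(\eta)$.
\end{prop}
\begin{proof}
Direct expansion shows that, for all $m,h\in C^2$,
\begin{equation}\label{identities}
\partial_m\alpha(m)=0,\qquad\alpha(m+h)=\alpha(m)-\partial_mh+\alpha(h).
\end{equation}
We also have $\|\partial_mf-\partial f\|\le(n+2)\|m-m_0\|\|f\|$ for $f\in C^n$.

For $f\in C^n$ and $\theta\in G$, put
\[
f^\dagger(a_1,\dots,a_n)=f(a_n^*,\dots,a_1^*)^*,\qquad f^\theta(a_1,\dots,a_n)=\theta^{-1}f(\theta a_1,\dots,\theta a_n).
\]
These operations generate a finite group of real-linear isometries of $C^n$. Call $m\in C^2$ \emph{invariant} if it is fixed by this group. The product $m_0$ is invariant. For $h\in C^2$ we have $(\partial h)^\dagger=-\partial(h^\dagger)$ and $(\partial h)^\theta=\partial(h^\theta)$. If $m$ is invariant, then $\alpha(m)^\dagger=-\alpha(m)$ and $\alpha(m)^\theta=\alpha(m)$. So when Theorem~\ref{cocycle} is applied to $g=\alpha(m)$ with $m$ invariant, we may average $h$ and assume that it is invariant.

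Let $\gamma_0=\|\alpha(m_0)\|$, which is $O(\eta)$ by Lemma~\ref{assoc}. We assume that $\eta\le\eta_1$, $20\gamma_0\le\eta_1$ and $160\gamma_0\le1$. Suppose that $m_j$ is invariant and that
\[
\|m_j-m_0\|\le4\gamma_0(1-2^{-j}),\qquad\gamma:=\|\alpha(m_j)\|\le2^{-j}\gamma_0.
\]
By \eqref{identities}, $\|\partial\alpha(m_j)\|\le20\gamma_0\gamma$. Theorem~\ref{cocycle} therefore gives an invariant $h$ with $\|h\|\le2\gamma$ and $\|\partial h-\alpha(m_j)\|\le\gamma/4$. For $m_{j+1}=m_j+h$ we obtain
\[
\|\alpha(m_{j+1})\|\le\gamma/4+32\gamma_0\gamma+8\gamma^2\le\gamma/2.
\]
Thus the induction continues. The $m_j$ converge to an invariant associative product $m$ with $\|m-m_0\|\le4\gamma_0$.

The map $m(1,\cdot)$ is $\id+O(\eta)$, hence invertible. Let $e=1+O(\eta)$ solve $m(1,e)=1$. Then $m(1,m(e,a))=m(1,a)$, so $e$ is a left unit. Similarly there is a right unit, and the two coincide.

Fix $n$. After a rescaling of its norm by $\|m\|=1+O(\eta)$, the space $M_n(A)$ is a Banach $*$-algebra under $m$. For $a\in M_n(A)$, the Schwarz inequality gives
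\begin{equation}\label{cstar}
\|m(a^*,a)\|\ge\|\Phi(a)\|^2-O(\eta)\|a\|^2\ge c\|a\|^2,
\end{equation}
where $c=1-O(\eta)$ does not depend on $n$. If $x=x^*$, then by \eqref{cstar} the exponentials $\exp(itx)$, formed with respect to $m$, are bounded for $t\in\mathbb R$. So $x$ has real spectrum. By a theorem of Pt\'ak~\cite{Pt}, in a Banach $*$-algebra with this property the function $|a|=r(m(a^*,a))^{1/2}$ is a C$^*$-seminorm, where $r$ is the spectral radius. Repeated squaring in \eqref{cstar} gives $r(x)\ge c\|x\|$ for $x=x^*$. Hence
\[
c\|a\|\le|a|\le\|m\|\,\|a\|.
\]
Thus $|\cdot|$ is a complete C$^*$-norm on each $M_n(A)$. By uniqueness of C$^*$-norms, these are the matrix norms of $B$.
\end{proof}

For von Neumann algebras the next lemma holds with any constant in place of $1+\delta$, by results of Pisier~\cite{Pi} and Christensen and Sinclair~\cite{CS}. For commutative algebras it follows from \cite{Am,IS}.

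\begin{lemma}\label{inj}
If $\delta$ is small, every $(1+\delta)$-injective C$^*$-algebra $B$ is injective.
\end{lemma}
\begin{proof}
Represent $B$ unitally in $B(H)$, and let $R$ be a projection onto $B$ with $\|R\|_\cb\le1+\delta$. By averaging we may assume that $R$ is $*$-preserving. Lemma~\ref{nearucp} gives a UCP map $R'=V^*\pi(\cdot)V$ with $R'=R+O(\delta)$. For a contraction $b\in M_n(B)$,
\[
(\pi(b)V-Vb)^*(\pi(b)V-Vb)=R'(b^*b)-R'(b^*)b-b^*R'(b)+b^*b=O(\delta).
\]
Apply (F4) to the derivation of $\{b\oplus\pi(b):b\in B\}$ implemented by $\left(\begin{smallmatrix}0&0\\V&0\end{smallmatrix}\right)$. We obtain $W=V+O(\sqrt\delta)$ with $\pi(b)W=Wb$ for all $b\in B$. Replacing $W$ by $W(W^*W)^{-1/2}$, we may assume that $W$ is an isometry.

Then $S=W^*\pi(\cdot)W$ is UCP, it fixes $B$ pointwise, and $\|S-R\|\le1/2$. Since $S-R$ and $S-\id$ vanish on $B$,
\[
\dist(Sx,B)\le\tfrac12\dist(x,B),\qquad\|Sx-x\|\le2\dist(x,B).
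\]
Therefore the powers of $S$ converge to a UCP idempotent with range $B$.
\end{proof}

\begin{theorem}\label{main}
There are absolute constants $\eta_0,C>0$ with the following property. Let $\Phi$ be an $\eta$-idempotent map on an injective C$^*$-algebra $N$, with $\eta\le\eta_0$. Then there are an injective C$^*$-algebra $B$ and UCP maps $\Delta:B\to N$ and $\Upsilon:N\to B$ such that
\[
\|\Delta\Upsilon-\Phi\|_\cb\le C\eta,\qquad\|\Upsilon\Delta-\id_B\|_\cb\le C\eta.
\]
Given a symmetry group $G$ of $\Phi$, one can arrange that $G$ acts on $B$ by symmetries and that $\Delta$ and $\Upsilon$ are equivariant.
\end{theorem}
\begin{proof}
Take $B$ and $\iota$ from Proposition~\ref{product}. The operator space $A$ is $\|P\|_\cb$-injective. So $B$ is $(1+O(\eta))$-injective, and it is injective by Lemma~\ref{inj}. Lemma~\ref{nearucp} now applies to both $\iota:B\to N$ and $\iota^{-1}P:N\to B$. It gives UCP maps $\Delta=\iota+O(\eta)$ and $\Upsilon=\iota^{-1}P+O(\eta)$, which become equivariant after averaging over $G$. Finally, $\Delta\Upsilon=P+O(\eta)$ and $\Upsilon\Delta=\id+O(\eta)$.
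\end{proof}

The order of the estimate is optimal, since any such pair of maps satisfies
\[
\|\Phi^2-\Phi\|_\cb\le3\|\Delta\Upsilon-\Phi\|_\cb+\|\Upsilon\Delta-\id\|_\cb.
\]

\begin{cor}\label{systems}
If $\epsilon$ is small, every $(1+\epsilon)$-injective operator system $X$ admits a complete isomorphism $T:B\to X$ from an injective C$^*$-algebra, with $\|T\|_\cb\|T^{-1}\|_\cb\le1+O(\epsilon)$.
\end{cor}
\begin{proof}
Let $R$ be a $*$-preserving projection from $B(H)$ onto $X$ with $\|R\|_\cb\le1+\epsilon$. By Lemma~\ref{nearucp} there is a UCP map $\Phi=R+O(\epsilon)$, and it is $O(\epsilon)$-idempotent. Apply Theorem~\ref{main} and put $T=R\Delta$. Both composites of $T$ with $\Upsilon|_X$ equal $\id+O(\epsilon)$, which proves the assertion.
\end{proof}

Kitaev~\cite{Ki} asks whether $\Phi$ itself must be close to a UCP idempotent, with a bound independent of the dimension. It need not be, so the factorization cannot be replaced by an approximation of this kind. The example is elementary and may have been noticed by others.

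\begin{prop}
There is $c>0$ such that, for all large $n$, some $(2/n)$-idempotent map on $M_{n-1}$ has completely bounded distance at least $c$ from every UCP idempotent on $M_{n-1}$.
\end{prop}
\begin{proof}
Let $v_1,\dots,v_n\in\cc^{n-1}$ be unit vectors with mutual inner products $-1/(n-1)$, and let $p_i$ be the projection onto $\cc v_i$. The maps
\[
\Delta(z)=\frac{n-1}{n}\sum_iz_ip_i,\qquad\Upsilon(x)=\big(\langle xv_i,v_i\rangle\big)_i
\]
between $\cc^n$ and $M_{n-1}$ are UCP. The stochastic matrix $\Upsilon\Delta$ has diagonal entries $1-1/n$, so $\|\Upsilon\Delta-\id\|_\cb=2/n$. Hence $\Phi=\Delta\Upsilon$ is $(2/n)$-idempotent.

Suppose that a UCP idempotent $L$ with range $\cA$ satisfies $\|L-\Phi\|_\cb\le\delta$. Both composites of the UCP maps $L\Delta:\cc^n\to\cA$ and $\Upsilon|_\cA$ equal $\id+O(\delta+1/n)$. If $\delta+1/n$ is small, then $\dim\cA=n$, and $(\cA,\cem)$ is commutative by Lemma~\ref{module}. Its minimal projections are then $n$ positive matrices of norm one with sum $1$. Taking traces gives $n\le n-1$, a contradiction.
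\end{proof}

\section{The normal case}\label{sec-normal}

The extension in Theorem~\ref{cocycle} need not be normal, so we restore normality afterwards.

\begin{theorem}\label{normal}
Suppose in Theorem~\ref{main} that $N$ is a von Neumann algebra and $\Phi$ is normal. After a change of the absolute constants, $B$ can be taken to be a von Neumann algebra, and $\Delta$ and $\Upsilon$ to be normal and equivariant.
\end{theorem}
\begin{proof}
Start with $B$, $\Delta$ and $\Upsilon$ from Theorem~\ref{main}. Let $\kappa:N^{**}\to N$ be the canonical normal surjection, and let $p$ be its central support. Let $\sigma:N\to N^{**}$ be the normal homomorphism $\sigma(x)=px$. Then $\kappa\sigma=\id$, and $\sigma\kappa$ is multiplication by $p$. Since $\Phi$ is normal, $\kappa\Phi^{**}=\Phi\kappa$. The maps
\[
\Delta_1=\kappa\Delta^{**}:B^{**}\to N,\qquad\Upsilon_1=\Upsilon^{**}\sigma:N\to B^{**}
\]
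are therefore normal equivariant completely positive contractions satisfying
\begin{equation}\label{normal1}
\Delta_1\Upsilon_1=\Phi+O(\eta),\qquad\Phi\Delta_1=\Delta_1+O(\eta).
\end{equation}
It follows that $\Theta=\Upsilon_1\Delta_1$ satisfies $\Theta^2=\Theta+O(\eta)$.

Put $e=\Upsilon_1(1)=\Theta(1)=\Upsilon^{**}(p)$. We have $\Theta(b)=\Upsilon^{**}(p\Delta^{**}(b))$, and $p$ is central. Lemma~\ref{module} gives
\[
\Theta(b)=eb+O(\sqrt\eta)=be+O(\sqrt\eta)
\]
for contractions $b$, at every matrix level. By the Dixmier averaging theorem, $e$ is within $O(\sqrt\eta)$ of a central positive contraction. Moreover $e=\Theta(e)+O(\eta)=e^2+O(\sqrt\eta)$. Hence there is a central projection $z\in B^{**}$ with $z=e+O(\sqrt\eta)$. It is $G$-invariant, because $e$ is invariant and distinct central projections have distance one. By \eqref{normal1} we have $\Delta_1(e)=1+O(\eta)$, and so $\Delta_1(1-z)=O(\sqrt\eta)$.

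Let $M=zB^{**}$, $\Delta_2=\Delta_1|_M$ and $\Upsilon_2=z\Upsilon_1$. The map $\Delta_1\Upsilon_1-\Delta_2\Upsilon_2$ is completely positive, and its norm is
\[
\|\Delta_1((1-z)e)\|\le\|(1-z)e\|\,\|\Delta_1(1-z)\|=O(\eta).
\]
Thus $\Delta_2\Upsilon_2=\Phi+O(\eta)$. Together with \eqref{normal1}, this shows that $\Theta_2=\Upsilon_2\Delta_2$ satisfies $\Theta_2^2=\Theta_2+O(\eta)$. On the other hand, $\Theta_2=\id_M+O(\sqrt\eta)$. Multiplying the former relation by $\Theta_2^{-1}$, we get $\Theta_2=\id_M+O(\eta)$.

Since $\Delta_2\Upsilon_2(1)\le\Delta_2(z)\le1$ and $\Upsilon_2\Delta_2(z)\le\Upsilon_2(1)\le z$, both maps are unital up to $O(\eta)$. Normalizing them as in Lemma~\ref{nearucp} preserves normality, equivariance and the estimates. Finally, $\id_M=(\Theta_2^{-1}\Upsilon_2)\Delta_2$ factors through $N$. So $M$ is $(1+O(\eta))$-injective, and it is injective by Lemma~\ref{inj}.
\end{proof}

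\section{The commutative case}\label{sec-comm}

A projection on a Banach space need not be positive or fix a unit. We deal with this by treating it as the corner of a completely positive map. The following lemma identifies the corresponding corner of $B$. For an automorphism $\gamma$ of a C$^*$-algebra $B$ with $\gamma^4=\id$, write $B_j=\{b\in B:\gamma(b)=i^jb\}$.

\begin{lemma}\label{corner}
Suppose that $B$ is injective and $B_0$ is commutative. Then $B_1$ is a $1$-injective Banach space. Suppose in addition that $\theta$ is a conjugate-linear symmetry of $B$ such that $\theta^2=\id$, $\theta(B_1)=B_1$, and $\theta(b)=b^*$ for $b\in B_0$. Then $B_1^\theta=\{x\in B_1:\theta(x)=x\}$ is a $1$-injective real Banach space.
\end{lemma}
\begin{proof}
Let $\Omega$ be the set of characters of $B_0$. For $\omega\in\Omega$, let $H_\omega$ be the Hilbert space obtained from $B_1$ with the form $\omega(x^*y)$. Left multiplication represents $B_0$ on $H_\omega$. For $x,y\in B_1$, the element $xy^*\in B_0$ acts as the rank one operator determined by $x$ and $y$. These operators commute, so $\dim H_\omega\le1$. Hence there is a linear functional $\chi_\omega$ on $B_1$ with
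\[
\omega(x^*y)=\overline{\chi_\omega(x)}\,\chi_\omega(y).
\]
For $x\in M_n(B_1)$ it follows that $\|x\|^2=\sup_\omega\|\omega(x^*x)\|=\sup_\omega\|\chi_\omega(x)\|^2$. So $J=(\chi_\omega)_\omega$ is a complete isometry from $B_1$ into $\ell_\infty(\Omega)$.

The space $B_1$ is the range of the completely contractive projection $\frac14\sum_{j=0}^3i^{-j}\gamma^j$ on $B$, so it is an injective operator space. Hence there is a contractive projection $R$ from $\ell_\infty(\Omega)$ onto $J(B_1)$. This proves the first assertion.

If $x,y\in B_1^\theta$, then $x^*y\in B_0$ is fixed by $\theta$, hence self-adjoint. After multiplication by a scalar of modulus one, each $\chi_\omega$ is therefore real on $B_1^\theta$. Since $B_1=B_1^\theta+iB_1^\theta$, the map $f\mapsto\operatorname{Re}Rf$ is a contractive projection from the real space $\ell_\infty(\Omega)$ onto $J(B_1^\theta)$.
\end{proof}

We write $d$ for the Banach--Mazur distance.

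\begin{theorem}\label{banach}
There are absolute constants $\epsilon_0,C>0$ such that the following hold for $0\le\epsilon\le\epsilon_0$ and every real or complex Banach space $X$.
\begin{enumerate}
\item[(i)] If $X$ is $(1+\epsilon)$-injective, then $d(X,C(K))\le1+C\epsilon$ for some extremally disconnected compact Hausdorff space $K$.
\item[(ii)] If $X$ is the range of a projection of norm at most $1+\epsilon$ on a space $L_1(\mu)$, then $d(X,L_1(\nu))\le1+C\epsilon$ for some measure $\nu$.
\end{enumerate}
\end{theorem}
\begin{proof}
In case (i), embed $X$ isometrically in $Z=\ell_\infty(\Gamma)$, and let $Q$ be a projection onto $X$ of norm at most $1+\epsilon$. In case (ii), let $Q_0$ be the given projection, and put $Z=L_1(\mu)^*$ and $Q=Q_0^*$. For real scalars we complexify $Z$ and $Q$, which does not change $\|Q\|$. In all cases $Z$ is then a commutative von Neumann algebra.

Every bounded operator $T$ on $\ell_\infty(\Gamma)$ or $L_1(\mu)$ has a modulus $|T|$ of the same norm. It is the least positive operator such that $|Tf|\le|T||f|$ for all $f$; see \cite[Chapter~IV, \S1]{Sc}. If $T^2=T$, minimality gives $|T|\le|T|^2$. Put $S=|Q|$ in case (i) and $S=|Q_0|^*$ in case (ii). Then
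\[
|Qf|\le S|f|,\qquad S1\le1+\epsilon,\qquad S\le S^2.
\]
Since $S^2-S$ is positive,
\begin{equation}\label{modulus}
\|S^2-S\|=\|S(S1-1)\|\le\epsilon(1+\epsilon).
\end{equation}

Let $\overline Qf=(Qf^*)^*$, and define $\Psi:M_2(Z)\to M_2(Z)$ by
\[
\Psi\begin{pmat}f_{11}&f_{12}\\f_{21}&f_{22}\end{pmat}=\frac1{1+\epsilon}\begin{pmat}Sf_{11}&Qf_{12}\\\overline Qf_{21}&Sf_{22}\end{pmat}.
\]
At a point $t$ of the spectrum of $Z$ we have $Sf(t)=\int f\,d\mu_t$ and $Qf(t)=\int f\varphi_t\,d\mu_t$, where $\mu_t$ is a positive measure and $|\varphi_t|\le1$. Thus $\Psi$ followed by evaluation at $t$ is an integral of Schur products with positive matrices. So $\Psi$ is a completely positive contraction. Bounded maps into $Z$ are completely bounded with the same norm, and hence \eqref{modulus} gives $\Psi^2=\Psi+O(\epsilon)$. Consequently
\[
\Phi(x,c)=\big(\Psi(x)+c(1-\Psi(1)),\,c\big)
\]
is an $O(\epsilon)$-idempotent UCP map on the injective von Neumann algebra $N=M_2(Z)\oplus\cc$. It is normal in case (ii).

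Let $\gamma$ be conjugation by the unitary $\operatorname{diag}(i,1)\oplus1$. For real scalars, let $\theta$ be entrywise complex conjugation. The map $\gamma$, together with $\theta$ in the real case, generates a symmetry group of $\Phi$. The algebra $N_0=Z\oplus Z\oplus\cc$ is commutative. The space $N_1$ is the upper right corner, which we identify with $Z$, and $\Phi$ acts on it as $Q/(1+\epsilon)$.

Take equivariant $B$, $\Delta$ and $\Upsilon$ from Theorem~\ref{main} in case (i), and from Theorem~\ref{normal} in case (ii). Since $\Delta(B_0)\subseteq N_0$, Lemma~\ref{module} shows that $B_0$ is commutative. In the real case, $\theta$ preserves $B_1$ because $\theta\gamma\theta=\gamma^{-1}$. Furthermore, $\Delta(\theta b)=\theta\Delta(b)=\Delta(b^*)$ for $b\in B_0$, and $\Delta$ is one-to-one, so $\theta b=b^*$. Let $Y=B_1$ for complex scalars and $Y=B_1^\theta$ for real scalars. By Lemma~\ref{corner}, $Y$ is $1$-injective. It is therefore isometric to $C(K)$ with $K$ extremally disconnected.

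The restrictions $\Delta:B_1\to Z$ and $\Upsilon:Z\to B_1$ are contractions with $\Delta\Upsilon=Q+O(\epsilon)$ and $\Upsilon\Delta=\id+O(\epsilon)$. As in Corollary~\ref{systems}, $Q\Delta$ is an isomorphism from $B_1$ onto $Q(Z)$ with distortion $1+O(\epsilon)$. In the real case it commutes with $\theta$, so it maps $Y$ onto the real part of $Q(Z)$. This proves (i).

In case (ii), $Y$ is weak$^*$ closed in the von Neumann algebra $B$, and $Q\Delta$ is weak$^*$ continuous. Restriction of functionals to $X$ is a weak$^*$ continuous isomorphism from the range of $Q_0^*$ onto $X^*$, with distortion at most $1+\epsilon$. The resulting isomorphism $Y\to X^*$ is therefore the adjoint of an isomorphism $X\to Y_*$ with distortion $1+O(\epsilon)$. Finally, a Banach space whose dual is isometric to a $C(K)$ space is isometric to an $L_1$-space, by Grothendieck's theorem and its complex version (see \cite{La}).
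\end{proof}

The linear order in (i) is optimal, because a space at distance $\lambda$ from a $1$-injective space is $\lambda$-injective. Passing to duals of finite-dimensional spaces shows the same for (ii). The proof uses commutativity to produce the diagonal entry $S$. We do not know whether Corollary~\ref{systems} has an analogue for arbitrary operator spaces.

\end{document}
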